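\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
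\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{bddthm}{Theorem \ref{thm:bounded}}
\newtheorem*{finthm}{Theorem \ref{thm:finite}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cns}[thm]{Construction}
\newtheorem{ntt}[thm]{Notation}
\newtheorem{ex}[thm]{Example}

\title{Zero-cycles on products of elliptic curves with arbitrary reduction over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Albanese kernel of any product of elliptic curves over a $p$-adic field is the direct sum of a finite group and a divisible group, as conjectured by Colliot-Th\'el\`ene. There is no hypothesis on the prime or on the reduction: the factors may all be wildly ramified and potentially supersingular over a $2$-adic field. The proof lowers the ramification index of a closed point by deforming it, and uses no regular model of the product.
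\end{abstract}

\tableofcontents

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth projective geometrically connected variety over $K$. We write $A_0(X)\subset \CH_0(X)$ for the classes of degree zero. If $X$ is a curve, $A_0(X)$ embeds in the group of rational points of the Jacobian, a compact $p$-adic Lie group. In higher dimension the \emph{Albanese kernel}
\[
T(X)=\ker\big(A_0(X)\rightarrow \mathrm{Alb}_X(K)\big)
\]
can be very large. A conjecture of Colliot-Th\'el\`ene \cite{CT95}, in the form given by Raskind and Spiess \cite{RS}, predicts that it is the direct sum of a finite group and a divisible group.

The difficulty lies at the prime $p$. The conjecture is recorded as open even for a product of two elliptic curves with good supersingular reduction \cite{GL,DC}. Bad reduction adds a second problem. If the curves become semistable only over an extension of degree divisible by $p$, a norm argument says nothing modulo $p$, and no regular model of the product is known in general.

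In this paper we prove the conjecture for all products of elliptic curves.

\begin{mainthm}
Let $p$ be any prime, and let $E_1,\dots,E_r$ be any elliptic curves over a finite extension of $\Q_p$. Then $T(E_1\times\dots\times E_r)$ is the direct sum of a finite group and a divisible group.
\end{mainthm}

The hardest case is that of wild reduction with $p=2$. We do not prove the conjecture for arbitrary varieties.

\subsection{Outline of this article}
We filter $\CH_0(X)/n$ by the subgroups $M_e(X)$ generated by the closed points of absolute ramification index at most $e$. In Section \ref{sec:bounded} we show that every step is finite, by reducing to a theorem of Deligne over the residue field.

\begin{bddthm}
Let $X$ be a projective $K$-scheme. Then $M_e(X)$ is finite for all $e$.
\end{bddthm}

It remains to see that the filtration stops. If it does not, there is a sequence of points of growing ramification, none of which is equivalent to less ramified ones. In Section \ref{sec:charts} we take the ultraproduct of such a sequence. We construct one regular ring, called a chart, over which the minimal equations of all the curves are defined and have a normal form near the given points (Proposition \ref{prop:normal}).

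In Section \ref{sec:main} we deform an integral point of the chart in such a way that the divisor of $p$ breaks into two parts. For $p=2$, the obstruction to lifting this deformation to the curves is a residue, which defines an Artin--Schreier extension of the parameter field. We choose the deformation so that this extension is totally ramified (Lemma \ref{lem:residue}). This gives the following.

\begin{finthm}
Let $X=E_1\times\dots\times E_r\times X_0$, where the $E_i$ are elliptic curves and $X_0$ has a smooth projective model over $\OO_K$. Then $\CH_0(X)/n$ is finite for all $n\ge1$.
\end{finthm}

Theorem \ref{thm:main} then follows from a computation with abelian integrals.

\subsection{Relation to previous work}
Away from $p$, the conjecture is understood through the work of Saito and Sato \cite{SS}. We use the following consequence, for which see also \cite{CT11}.

\begin{thmx}\label{thm:SS}
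Let $X$ be smooth, projective and geometrically connected over $K$. Then $A_0(X)/\ell=0$ for all but finitely many primes $\ell$.
\end{thmx}

At $p$, Raskind and Spiess \cite{RS} treat products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction. Gazaki and Leal allow one supersingular factor \cite[Theorem 1.2]{GL}.

\begin{thmx}\label{thm:GL}
Suppose that $E_1,\dots,E_r$ have good or split multiplicative reduction, and that at most one of them has supersingular reduction. Then the conjecture holds for their product.
\end{thmx}

Both proofs work in Somekawa $K$-groups and rest on the projection formula. Gazaki and Leal point out that this formula does not seem to suffice for two supersingular curves. De Las Penas Castano \cite{DC} finds further relations in that case from curves of genus $2$, and obtains evidence for the conjecture. Theorem \ref{thm:main} removes all the hypotheses of Theorem \ref{thm:GL}.

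Several of our tools have older relatives. Comparing cycles through a thickened special fibre is the theme of \cite{KEW}. The polynomial map in the proof of Theorem \ref{thm:bounded} imitates Greenberg's functor \cite{Gr}. Proposition \ref{prop:LU} is a variant of the uniformisation of Abhyankar places of Knaf and Kuhlmann \cite{KK}. Proposition \ref{prop:normal} is modelled on the loop for the types $\mathrm{I}_m^*$ in Tate's algorithm \cite{Ta}. Deformations of arcs, or wedges, go back to Lejeune-Jalabert \cite{LJ}.

\subsection{Conventions and notation}
We denote by $\OO_K$, $\pi$ and $k$ the ring of integers, a uniformiser and the residue field of $K$. We fix $n\ge1$, and $N$ such that $\pi^N\in np^2\OO_K$. For a finite extension $L/K$, we write $k_L$ for the residue field and $e(L)$ for the ramification index over $\Q_p$. If $X$ is proper and $z\in X(L)$, then $[z]\in\CH_0(X)/n$ is the push-forward of the fundamental class of $\Spec L$. Thus $M_e(X)$ is generated by the $[z]$ with $e(L)\le e$.

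An \emph{arithmetic surface} is a normal integral scheme of dimension $2$, projective and flat over $\OO_K$. In characteristic $2$ we set $\wp(x)=x^2-x$.

\section{Points of bounded ramification}\label{sec:bounded}
In this section $X$ is any projective $K$-scheme.

\subsection{Divisors on arithmetic surfaces}
Let $\CC$ be an arithmetic surface, and set $\CC_N=\CC\otimes\OO_K/\pi^N$.

\begin{lem}\label{lem:pic}
The kernel of $\Pic(\CC)\to\Pic(\CC_N)$ is contained in $n\Pic(\CC)$.
\end{lem}
\begin{proof}
By Grothendieck's existence theorem we may work on the $\pi$-adic completion. A class in the kernel comes from $H^1(1+\pi^N\hat\OO)$. By the exponential series, the $n$th power map $1+n^{-1}\pi^N\hat\OO\to1+\pi^N\hat\OO$ is an isomorphism.
\end{proof}

\begin{cns}\label{cns:G}
Let $Y$ be a union of components of the reduced special fibre $\CC_0$. Let $U\subset Y$ be a dense open subset at whose points $\CC$ and $\CC_0$ are regular. Let $y\in U$ be closed, and let $(x,w)$ be regular parameters at $y$, with $x$ an equation of $\CC_0$. Then $w=0$ defines a prime divisor which meets the special fibre only at $y$. We call it \emph{transversal at $y$}. The absolute ramification index of its generic point is the multiplicity of $x$ in $p$.

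Let $\JJ\subset\OO_{\CC_N}$ be the ideal of sections supported on $Y$. We set $\GG=\ker(\OO_{\CC_N}^\times\to(\OO_{\CC_N}/\JJ)^\times)$, and we let $\overline\GG$ be its image in $\OO_{\CC_0}^\times$. At a closed point $y\in Y$, the stalk $\overline\GG_y$ contains all rational functions on $Y$ which are close enough to $1$ on the branches at $y$.
\end{cns}

\begin{lem}\label{lem:transversal}
Let $f:\CC_K\to X$ be a morphism.
\begin{enumerate}[(i)]
\item Let $D$ be a horizontal Cartier divisor which meets no component of $\CC_0$ outside $Y$. In $\CH_0(X)/n$, the class $f_*D_K$ is a combination of classes of transversal divisors.
\item Suppose that $Y$ is irreducible, and that all divisors transversal at $y\in U$ have the same class $\lambda(y)\in\CH_0(X)/n$. If $g\in k(Y)^\times$ lies in $\overline\GG_y$ for all $y\in Y\setminus U$, then $\sum_{y\in U}\ord_y(g)\lambda(y)=0$.
\end{enumerate}
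\end{lem}
\begin{proof}
A divisor as in (i) has a class in $H^1(\GG)$, and this determines its image in $\CH_0(X)/n$ by Lemma \ref{lem:pic}. The group $H^1(\overline\GG)$ is the id\`ele class group of $Y$ modulo the stalks $\overline\GG_y$. By weak approximation it is generated by the points of $U$, and the divisor in (ii) is zero in it. Hence it is enough to show that the kernel of $H^1(\GG)\to H^1(\overline\GG)$ is generated by differences of two divisors transversal at the same point.

Let $\mathcal N$ be the nilradical of $\OO_{\CC_N}$. The kernel of $\GG\to\overline\GG$ is filtered by the sheaves $1+\JJ\cap\mathcal N^i$, $i\ge1$. The graded pieces $\mathcal L_i$ are coherent on $\CC_0$ and supported on $Y$. The difference of the divisors $w+cx^i=0$ and $w=0$ has a class in $H^1(1+\JJ\cap\mathcal N^i)$, whose image in $H^1(\mathcal L_i)$ is the polar part $cx^i/w$. These polar parts span $H^1(\mathcal L_i)$. Indeed, by Serre duality a linear form killing them is a map $\mathcal L_i\to\omega_{\CC_0}$ which vanishes at every point of $U$, so it is zero. We conclude by descending induction on $i$.
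\end{proof}

\begin{prop}\label{prop:local}
Let $A$ be a complete regular local $\OO_K$-algebra with finite residue field and regular parameters $u,\sigma$, such that $A/\sigma=\OO_L$ with $L/K$ finite. Suppose that $p=\varepsilon h_1^{e_1}h_2^{e_2}$, where $\varepsilon$ is a unit and $h_1,h_2\in\m_A\setminus\m_A^2$ generate an $\m_A$-primary ideal. If $z\in X(L)$ lifts to $X(A[1/p])$, then $[z]\in M_{\max(e_1,e_2)}(X)$.
\end{prop}
\begin{proof}
Write $A=B/(q)$, where $B=\OO'[[u,\sigma]]$ and $\OO'$ is unramified over $\OO_K$. Write $\OO_L=\OO'[u]/(P)$. Since $A[1/p]$ is a principal ideal domain, the lift has homogeneous coordinates $f_i\in B$, not all in $(P,\sigma)$. Choose $f_i^0\in\OO'[u]$ congruent to $f_i$ modulo $(P,\sigma)$, and lift $\varepsilon,h_1,h_2$ to $B$. With $G$ running over homogeneous equations of $X$, we have
\[
q\in B^\times P+B\sigma,\qquad p-\varepsilon h_1^{e_1}h_2^{e_2}\in(q),\qquad G(f)\in(q),\qquad f_i-f_i^0\in(P,\sigma).
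\]
By Artin approximation \cite[Theorem 1.10]{Ar}, this system has an arbitrarily close solution in the henselisation of $\OO'[u,\sigma]$. The conditions on $\varepsilon,h_1,h_2$ are open, so they persist.

Spreading out and compactifying, we get an arithmetic surface $\CC$, a regular point $y$ and a morphism $\CC_K\to X$. The prime divisor $\sigma=0$ through $y$ has generic point $\Spec L$, which maps to $z$. The components through $y$ have multiplicity $e_1$ or $e_2$ in $\dv(p)$. We apply Lemma \ref{lem:transversal}, (i) to their union.
\end{proof}

\subsection{Reduction to the residue field}
We recall Deligne's finiteness theorem \cite[Theorem 8.1]{EK}. Let $V$ be smooth and connected over a finite field. Let $\overline V$ be a normal compactification, and $D$ an effective Cartier divisor with support $\overline V\setminus V$. Consider the normalisations $\phi:Z\to\overline V$ of the integral curves which meet $V$, and the functions $g$ on $Z$ with $g\equiv1$ modulo $\phi^*D$. Then the quotient of $Z_0(V)$ by the cycles $\phi_*\dv(g)$ has a finite degree zero part. In particular it is finitely generated.

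\begin{defn}
Let $\VV$ be smooth of finite type over $\OO_K$. A morphism $f:\VV_K\to X$ is \emph{rigid} if, for all finite unramified $L/K$ and all $z\in\VV(\OO_L)$, the class $[f(z)]$ only depends on the image of $z$ in $\VV(k_L)$. Lifting closed points then defines a homomorphism $\lambda:Z_0(\VV_k)\to\CH_0(X)/n$.
\end{defn}

\begin{prop}\label{prop:rigid}
If $f$ is rigid, the image of $\lambda$ is finite.
\end{prop}
\begin{proof}
Every integral subscheme of $\VV_k$ has a dense open subset which lifts to a smooth subscheme of $\VV$. By Noetherian induction we may therefore suppose that $V=\VV_k$ is integral, and that $\VV$ is an affine open subset of $\Spec\OO_K[t_1,\dots,t_d,y]/(P)$. Here $P$ is monic of degree $m$ in $y$, and $P_y=\partial P/\partial y$ is invertible on $\VV$. Let $\delta$ be the degree of $P$ in $t$. Let $\overline V$ be a normal projective compactification whose boundary is the support of an effective Cartier divisor $D_0$. We show that $\lambda$ kills Deligne's relations for some multiple $D$ of $D_0$.

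Let $\phi:Z\to\overline V$ be as above. Set $Z^\circ=\phi^{-1}(V)$, and let $\overline t_i,\overline y\in k(Z)$ be the pull-backs of the coordinates. Let $\ZZ$ be a smooth projective lift of $Z$ over $\OO_K$, and let $\Sigma\subset Z^\circ$ be finite. In the semilocal ring of $\ZZ$ at $\Sigma\cup(Z\setminus Z^\circ)$, choose $a$ whose reduction is a least common denominator of the $\overline t_i$. Lifting the numerators, we get lifts $t_i$ with $at_i$ in that ring. Let $U\subset Z^\circ$ be the set of points at which all the $t_i$ are regular on $\ZZ$. The set $\Sigma'=Z^\circ\setminus U$ is finite and disjoint from $\Sigma$.

Near $U$, the scheme $\ZZ\times_{\A^d}\VV$ is \'etale over $\ZZ$, and $\phi$ gives a section over $U$. So it has a connected open subset $\mathcal W$ with special fibre $U$. The normalisation $\CC$ of $\ZZ$ in the function field of $\mathcal W$ contains $\mathcal W$, and $f$ induces $\CC_K\to X$. The closure $Y$ of $U$ in $\CC$ is isomorphic to $Z$. Since $f$ is rigid, Lemma \ref{lem:transversal}, (ii) applies.

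We bound $\overline\GG$ at a point $z\in Z\setminus Z^\circ$. The element $\eta=a^\delta y$ is a root of the monic polynomial $Q(T)=a^{\delta m}P(t,T/a^\delta)\in\OO_{\ZZ,z}[T]$. Its restriction $\overline\eta$ to $Y$ is a simple root of $\overline Q$. We write
\[
\overline Q=(T-\overline\eta)\overline Q_1,\qquad \Delta=\overline Q_1(\overline\eta)=\overline a^{\,\delta(m-1)}P_y(\overline t,\overline y).
\]
By Hensel's lemma, $Y$ is the only component of $\CC_0$ on which $\eta$ reduces to $\overline\eta$. So if $Q_1$ lifts $\overline Q_1$, then $Q_1(\eta)$ vanishes on the other components. These have multiplicity at most $m$ in $\dv(\pi)$, hence $Q_1(\eta)^{mN}\in\JJ$ and $1+\m_z\Delta^{mN}\subset\overline\GG_z$. The functions $t_i$ and $P_y^{-1}$ on $V$ have bounded poles along $D_0$. Thus there is a multiple $D$ of $D_0$, independent of $Z$ and $\Sigma$, with $mN\ord_z\Delta<\ord_z\phi^*D$.

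We have shown that $\lambda(\phi_*\dv g)=0$ if $g\equiv1$ modulo $\phi^*D$ and $g$ is close enough to $1$ on $\Sigma'$. Repeating the construction with $\Sigma'$ in place of $\Sigma$, we get the same statement for a set $\Sigma''$ disjoint from $\Sigma'$. By weak approximation, any $g\equiv1$ modulo $\phi^*D$ is a product of one function of each kind.
\end{proof}

\begin{thm}\label{thm:bounded}
Let $X$ be a projective $K$-scheme. Then $M_e(X)$ is finite for all $e$.
\end{thm}
\begin{proof}
A closed point of ramification index at most $e$ gives a point of $\mathrm{Hilb}^i(X)$ over an unramified extension of $K$, with $i\le e$. By Hironaka's theorem and Noetherian induction, there is a smooth projective $W\to\coprod_{i\le e}\mathrm{Hilb}^i(X)$ to which all field-valued points lift. The universal family defines a map $\CH_0(W)\to\CH_0(X)$. Hence we may suppose $X$ smooth, and consider only points over unramified extensions $L/K$.

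By N\'eron's smoothening \cite[\S3.1, Theorem 3]{BLR}, all these points extend to a smooth model of finite type. So it is enough to treat $\UU(\OO_L)$, where $\UU_K$ is open in $X$ and $t:\UU\to\A^d$ is \'etale.

Let $z,z'\in\UU(\OO_L)$ be congruent modulo $\pi^N$, and write $t(z')=t(z)+\pi^Nb$. The pull-back of $\UU$ to the line $s\mapsto t(z)+sb$ is a smooth curve over $\OO_L$, on which $z$ and $z'$ give sections congruent modulo $\pi^N$. Compactifying it, we get $[z]=[z']$ by Lemma \ref{lem:pic}.

Let $\VV$ be the pull-back of $\UU$ along
\[
\A^{dN}\rightarrow\A^d,\qquad (t_{ij})\mapsto\Big(\sum_{j=0}^{N-1}\pi^jt_{ij}^{p^N}\Big)_i.
\]
Two points of $\VV(\OO_L)$ which are congruent modulo $\pi$ have images congruent modulo $\pi^N$. Hence $\VV_K\to X$ is rigid. Since $k_L$ is perfect, every point of $\UU(\OO_L)$ is congruent modulo $\pi^N$ to the image of a point of $\VV(\OO_L)$. We conclude by Proposition \ref{prop:rigid}.
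\end{proof}

\section{Charts}\label{sec:charts}
\begin{ntt}\label{ntt:ultra}
Let $(L_\nu)_{\nu\ge1}$ be finite extensions of $K$ such that $e(L_\nu)$ and $|k_{L_\nu}|$ tend to infinity. We fix a non-principal ultrafilter, to which ``almost all $\nu$'' refers. Let $H$ and $V$ be the ultraproducts of the $L_\nu$ and of the $\OO_{L_\nu}$. The normalised valuations define a henselian valuation $v$ on $H$, which we extend to $\overline H$. The residue field of $V$ is perfect and uncountable. The value group $\Gamma$ of $H$ is an ultrapower of $\Z$. An element of $\Gamma$ is \emph{finite} if it lies in $\Z$, and \emph{infinite} otherwise. For instance, $v(p)$ is infinite.
\end{ntt}

\subsection{Abhyankar subfields}
Let $\Lambda\subset H$ be a finitely generated extension of $\Q_p$. We say that $\Lambda$ is \emph{Abhyankar} if its transcendence degree is the sum of the rank of $v(\Lambda^\times)/\Z v(p)$ and the transcendence degree of its residue field. Its value group and its residue field are then finitely generated. By the generalised stability theorem \cite[Theorem 1.1]{Ku}, an Abhyankar field is defectless.

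\begin{lem}\label{lem:witness}
Let $\Lambda$ be Abhyankar, $x\in H$ and $\gamma\in\Gamma$. Suppose that $v(x-\alpha)\ge\gamma$ for some $\alpha\in\overline H$ algebraic over $\Lambda$. Then there is $x'\in H$ with $v(x'-\alpha)=\gamma$, and hence $v(x'-x)\ge\gamma$, such that $\Lambda(x')$ is Abhyankar.
\end{lem}
\begin{proof}
Take $x'=x+bt$ with $v(b)=\gamma$ and $t\in V$. The equality $v(x'-\alpha)=\gamma$ excludes at most one residue class of $t$. If $\gamma\notin\Q\,v(\Lambda^\times)$, we are done. Otherwise, choose $b_0$ algebraic over $\Lambda$ of value $\gamma$. The residue of $(x'-\alpha)/b_0$ is a non-constant affine function of the residue of $t$. For a suitable $t$, it is transcendental over the countable residue field of $\Lambda$.
\end{proof}

Taking $x=\alpha=0$, we can adjoin to $\Lambda$ an element of any given value.

\subsection{Charts and their refinements}
\begin{defn}
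A \emph{prechart} consists of a local ring $S$, essentially \'etale over $\Z_p[x_0,\dots,x_d,y_1,\dots,y_{d'}]$, a local homomorphism of $\Z_p$-algebras $\varphi:S\to V$, and a monomial $h\in S$ with $\varphi(h)=p$. A \emph{monomial} is a unit times a product of powers of the $x_j$. We write $v$ for $v\circ\varphi$, and we require the $v(x_j)$ to be positive and linearly independent over $\Z$. A \emph{chart} is a prechart with $v(x_0)=1$.

We set $R=S/(p-h)$, and we often denote the prechart by $R$. This ring is regular, and the $x_j$ are part of a regular system of parameters. A \emph{refinement} is a homomorphism $S\to S'$ of (pre)charts which respects $\varphi$ and $h$ and sends monomials to monomials.
\end{defn}

\begin{lem}\label{lem:refine}
Given a chart, each of the following can be achieved by a refinement.
\begin{enumerate}[(a)]
\item A given element of $V$ lies in the image of $\varphi$.
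\item Of two given monomials, the one of smaller value divides the other.
\item Given $f\in R$ and a finite $i\ge 0$ with $v(f)\ge i$, the element $f$ is divisible by $x_0^i$.
\item If $p=2$: every element of $R$ is of the form $b^2+x_0c^2$ modulo $2$, and every monomial of $R$ is a unit times a power of $x_0$ times the square of a monomial.
\end{enumerate}
Part (b) also holds for precharts.
\end{lem}
\begin{proof}
In each case we make a polynomial substitution in the coordinates, pull $S$ back, and localise at the centre of $V$. For (a), we add a coordinate $y$.

For (b), recall Perron's lemma: in a finitely generated totally ordered group, finitely many positive elements lie in the monoid generated by some basis of positive elements. This gives a monomial substitution in the $x_j$. In a chart, $x_0$ remains a coordinate, since $1$ is the least positive value.

For (c), choose the $y$'s so that $\m_S=(p,x_0,\dots,x_d,y_1,\dots,y_l)$. This is possible because the residue field is separably generated over $\F_p$. Substitute $x_j=x_0x_j'$ for $j\ge1$, and $y_j=x_0y_j'$ for $j\le l$. Then $\m_R$ maps into $(x_0)$. We repeat this $i$ times.

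For (d), every element of $V$ is of the form $b^2+\varphi(x_0)c^2+2f$, because this holds in each $\OO_{L_\nu}$. So we can substitute
\[
y_i=b_i^2+x_0c_i^2+2f_i,\qquad x_j=x_0^{\epsilon_j}x_j'^2\,(b_j'^2+x_0c_j'^2+2f_j')\quad(j\ge1),
\]
where $\epsilon_j\in\{0,1\}$ and the last factor is a unit. The elements $b^2+x_0c^2$ form a subring of $S'/2$, and $S/2$ is generated by its squares and its coordinates.
\end{proof}

\begin{prop}\label{prop:LU}
Let $\Lambda$ be Abhyankar, and let $\Sigma$ be a finite subset of $\Lambda\cap V$. There is a chart such that $R\to V$ is injective and the non-zero elements of $\Sigma$ are monomials of $R$.
\end{prop}
\begin{proof}
We may suppose that $\Sigma$ contains an element of value $1$. A prechart in which this element is a monomial is a chart, up to renumbering.

Call a prechart \emph{tight} if the residues of the $y_i$ are algebraically independent. Then $\m_R=(x_0,\dots,x_d)$. Let $f\in R$ be non-zero. The minimal generators of the smallest monomial ideal containing $f$ occur in $f$ with unit coefficients. So $f$ is a finite sum of monomials of distinct values. The refinements (b) preserve tightness and turn $f$ into a monomial. Consequently $R\to V$ is injective, and any non-zero element of $V\cap\Frac R$ is a monomial after such a refinement. Hence it is enough to find a tight prechart with $\Sigma\subset\Frac R$.

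Choose $\xi_0,\dots,\xi_d\in\Lambda$ whose values are positive and form a basis of $v(\Lambda^\times)$. We number them so that $v(p),v(\xi_1),\dots,v(\xi_d)$ are independent. Let $y_1,\dots,y_{d'}$ lift a separating transcendence basis of the residue field. Set $\Lambda_0=\Q_p(\xi_1,\dots,\xi_d,y)$. Let $\Lambda_1$ be the maximal unramified extension of the henselisation $\Lambda_0^h$ in $\Lambda^h\subset H$. Since $\Lambda_0$ is defectless, $\Lambda^h=\Lambda_1(\xi_0)$, and the degree $m$ of this extension is the order of $v(\xi_0)$ modulo $v(\Lambda_0^\times)$. In the minimal equation $\xi_0^m+\dots+c_1\xi_0+c_0=0$, only the two extreme terms can have equal values. Hence $v(\xi_0^m)=v(c_0)<v(c_i\xi_0^i)$ for $0<i<m$.

We start with the tight prechart given by $x_0\mapsto p$, $x_j\mapsto\xi_j$ and $h=x_0$. Its fraction field is $\Lambda_0$. The valuation ring of $\Lambda_1$ is ind-\'etale over that of $\Lambda_0$. So by refinements (b) and \'etale extensions of $S$, we can put any finite subset of $\Lambda_1$ in $\Frac R$. We do this for the coefficients of the elements of $\Sigma$ in the basis $(\xi_0^i)$, and we make the non-zero $c_i$ monomials. Write $c_0=\varepsilon x^b$, with $\varepsilon$ a unit.

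Among the Laurent monomials in $x_0,\dots,x_d$ and a new variable $\xi\mapsto\xi_0$, those of value $0$ are the powers of $w=\xi^m/x^b$. By Perron's lemma, we can complete $w$ to a basis $w,x_0',\dots,x_d'$ with $v(x_j')>0$, such that $x_j$, $\xi$ and $c_i\xi^i/x^b$ $(0<i<m)$ all lie in the ideal $(x')$ after substitution. On the pull-back of $S[\xi]$ to $\Z_p[x',w^{\pm1},y]$, the minimal equation divided by $x^b$ is congruent to $w+\varepsilon$ modulo $(x')$. Its derivative in $w$ is $1$ modulo $(x')$. So the quotient by this equation, localised at the centre of $V$, is essentially \'etale over $\Z_p[x',y]$. This is the required prechart.
\end{proof}

\subsection{Weierstrass equations over a chart}
We write Weierstrass equations as $F=\eta^2+a_1\xi\eta+a_3\eta-\xi^3-a_2\xi^2-a_4\xi-a_6$. Moving the origin to $(b,c)$ fixes $a_1$, and replaces $a_2,a_3,a_4,a_6$ with
\begin{equation}\label{eq:translate}
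a_2+3b,\qquad a_3+a_1b+2c,\qquad a_4+2a_2b-a_1c+3b^2,\qquad -F(b,c).
\end{equation}
The shear $\eta\mapsto\eta+s\xi$ replaces $a_1,a_2,a_4$ with $a_1+2s$, $a_2-sa_1-s^2$, $a_4-sa_3$.

\begin{prop}\label{prop:normal}
Let $E_1,\dots,E_r$ be elliptic curves over $K$, and let $P_i\in E_i(H)$. There is a chart, with $R\to V$ a homomorphism of $\OO_K$-algebras, such that each pair $(E,P)=(E_i,P_i)$ has a Weierstrass equation over $R$ which defines $E$ over $R[1/p]$ and is of one of the following types.
\begin{enumerate}[(I)]
\item The point $P$ reduces to a smooth point of the fibre.
\item $P=(0,0)$, and there is a monomial $\mu$ with $(a_3,a_4)=(\mu)$ and $a_6\in(\mu^2)$.
\item $p=2$, $P=(0,0)$, and there are monomials $\mu,\theta$ with
\[
(a_3,a_4)=(\mu\theta),\qquad a_6\in(\mu^2),\qquad (a_2)=(x_0),\qquad \theta\in(x_0^2),\qquad 2,a_1,\mu\in(\theta^3).
\]
\end{enumerate}
\end{prop}
\begin{proof}
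In Steps 1 and 2 we enlarge an Abhyankar field $\Lambda\supset K$, for each curve in turn. The three types persist under refinement, so Steps 3 and 4 can also be done one curve at a time.

\emph{Step 1: a minimal equation over $\Lambda$.} Fix an equation of $E$ over $\OO_K$. Minimal equations over the $L_\nu$ give a minimal equation over $V$. It is obtained from the fixed one by a substitution $(\xi,\eta)\mapsto(\rho^2\xi+b,\rho^3\eta+s\rho^2\xi+c)$, with $\rho,b,s,c\in V$.

Let $(\rho_0,b_0,s_0,c_0)$ be a substitution over $\overline K$ which leads to an integral equation with $\Delta$ or $c_4$ a unit. This equation is minimal over $\overline H$. Hence the substitution leading to it from any integral equation is integral; the proof of \cite[VII.1.3]{Si} works over any valuation ring. This means that
\[
v(b-b_0)\ge2v(\rho),\qquad v(s-s_0)\ge v(\rho),\qquad v\big(c-c_0-s_0(b-b_0)\big)\ge3v(\rho).
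\]
Changing the minimal equation, we may successively multiply $\rho$ by a unit and move $b,s,c$ by elements of $\rho^2V,\rho V,\rho^3V$. By Lemma \ref{lem:witness}, we may therefore suppose that $\rho,b,s,c\in\Lambda$. If $P$ reduces to a smooth point, we will be in type (I). From now on we suppose that it does not, so that $P=(\xi_P,\eta_P)\in V^2$.

\emph{Step 2: approximating $P$ over $\Lambda$.} For the moment, move the origin to $P$, so that $a_6=0$. Set $J=\min(v(a_3),v(a_4))$ and $b_2=a_1^2+4a_2$. We define
\[
\delta=J\ \text{ if $J$ is finite},\qquad \delta=\big\lceil\tfrac12\min(J,v(b_2))\big\rceil\ \text{ otherwise},\qquad m=J-\delta.
\]
Suppose that $\delta$ is infinite. By minimality, no shear can achieve both $v(a_1)\ge1$ and $v(a_2)\ge2$. For odd $p$, completing the square would do so. Hence $p=2$, and $v(a_1)$ is infinite. The residue field is perfect, so a shear gives $v(a_2)\ge1$, and thus $v(a_2)=1$. Then $v(b_2)=\min(2v(a_1),2v(2)+1)$. We conclude that, before or after the shear,
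\begin{equation}\label{eq:delta}
v(2),\ v(a_1),\ m\ \ge\ \delta-1\qquad\text{if $\delta$ is infinite.}
\end{equation}

We claim that $v(\xi_P-\alpha)\ge m$ for some $\alpha$ algebraic over $\Lambda$. This is trivial if $J$ is finite. In general, a polynomial $\sum c_i\xi^i$ has a root of value at least $(v(c_0)-v(c_i))/i$, for each $i\ge1$. If $v(b_2)\le J$, we apply this with $i=2$ to the $2$-division polynomial $4\xi^3+b_2\xi^2+\dots+a_3^2$. If $v(b_2)>J$ and $J$ is infinite, then $p=2$, and we apply it with $i=4$ to the $3$-division polynomial $3\xi^4+\dots+(a_2a_3^2-a_1a_3a_4-a_4^2)$. In both cases $\alpha$ is the abscissa of a torsion point.

We go back to the equation $F$ of Step 1. By Lemma \ref{lem:witness}, we may suppose that $\Lambda$ contains $\xi'$ with $v(\xi'-\xi_P)\ge m$. Then $v(F(\xi',\eta_P))\ge2m$, so $F(\xi',\eta)$ has a root $\alpha'$ with $v(\eta_P-\alpha')\ge m$. So we may also suppose that $\Lambda$ contains $\eta'$ with $v(\eta'-\eta_P)\ge m$. We adjoin elements $\mu$ and $\theta$, with $v(\mu)=m$, $\theta=1$ if $\delta$ is finite, and $v(\theta)=\delta-1$ otherwise. Move the origin to $(\xi',\eta')$. By \eqref{eq:translate} and \eqref{eq:delta}, we have in $V$
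\begin{equation}\label{eq:state}
a_3,a_4\in(\mu\theta),\qquad a_6\in(\mu^2),\qquad 2,a_1,\mu\in(\theta).
\end{equation}

\emph{Step 3: passing to a chart.} By Proposition \ref{prop:LU} and Lemma \ref{lem:refine}, (b), there is a chart $R\subset V$ which contains $\OO_K$ and all the above elements of $\Lambda$, for all the curves, and in which \eqref{eq:state} holds. Each $\rho$ divides the discriminant of the fixed equation, so it is invertible in $R[1/p]$.

By Lemma \ref{lem:refine}, (a), a translation by an element of $\mu R^2$ gives $P=(0,0)$. If $\delta$ is infinite, a shear over $R$ gives $v(a_2)=1$. Both operations preserve \eqref{eq:state}. Now $i=J-v(\mu\theta)$ is finite, and $\varphi(a_6)=0$. By Lemma \ref{lem:refine}, (c), we can replace $\mu$ with $x_0^i\mu$ and keep \eqref{eq:state}. Then $(a_3,a_4)=(\mu\theta)$. If $\delta$ is finite, we are in type (II). Otherwise we also arrange that $(a_2)=(x_0)$ and $\theta\in(x_0^2)$.

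\emph{Step 4: shrinking $\theta$.} Set $c=a_6/\mu^2$, and apply Lemma \ref{lem:refine}, (d). Modulo $2$, we have $a_2=f_0^2+x_0f_1^2$, and $f_1$ is a unit because $v(a_2)=1$. It follows that $c\equiv\sY_1^2-a_2\sX_1^2$ modulo $2$, for some $\sX_1,\sY_1\in R$. Moreover $(\theta)=(\tau^2x_0^\epsilon)$, for a monomial $\tau$ and $\epsilon\in\{1,2\}$.

Since $\varphi(c)=0$, both $2v(\sY_1)$ and $2v(\sX_1)+1$ are at least $v(2)\ge2v(\tau)+1$. By Lemma \ref{lem:refine}, (a), we can thus change $\sX_1,\sY_1$ by multiples of $\tau$ into elements $\sX,\sY$ of $\ker\varphi$. We move the origin to $(\mu\sX,\mu\sY)$. We have
\[
F(\mu\sX,\mu\sY)/\mu^2\equiv\sY^2-a_2\sX^2-c\equiv0\pmod{\tau^2},
\]
so the new $a_6$ is divisible by $(\mu\tau)^2$. By \eqref{eq:translate}, the ideals $(a_3,a_4)$ and $(a_2)$ do not change. Hence we may replace $(\mu,\theta)$ with $(\mu\tau,\theta/\tau)$. This halves $v(\theta)$, up to a finite error. After doing it twice, we are in type (III) by Lemma \ref{lem:refine}, (b).
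\end{proof}

\section{Finiteness}\label{sec:main}
We keep Notation \ref{ntt:ultra}. We fix points $P_{i,\nu}\in E_i(L_\nu)$, and a chart given by Proposition \ref{prop:normal} for their ultraproducts $P_i$. Since $v(p)$ is infinite, some $x_j$ with $j\ge1$ divides $h$. We may suppose that $x_1$ occurs in $h$, with exponent $l>0$.

\subsection{Wedges}
\begin{ntt}\label{ntt:form}
For a curve of type (III), set $G(\sX,\sY)=F(\mu\sX,\mu\sY)/\mu^2$. Then
\begin{equation}\label{eq:G}
G\equiv\sY^2+a\sX^2+\theta(\alpha\sX+\beta\sY)+c\pmod{\theta^3},
\end{equation}
where $(a)=(x_0)$, $(\alpha,\beta)=R$, and $c=G(0,0)$ lies in $\ker\varphi$. By Lemma \ref{lem:refine}, (c), we may suppose that $\alpha$ is a unit or a multiple of $x_0$. We lift $a,\alpha,\beta,\theta,c$ to elements of $S$ of the same shape. Then $g=\alpha^2+a\beta^2$ generates $S$ or $(x_0)$. So $\vartheta=g\theta$ is a monomial, and $\vartheta^2$ divides $h$. We attach to the curve the differential form
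\[
\omega=gc\,da/\vartheta^2\quad\text{on }\Spec(S/2)[1/x_0\cdots x_d].
\]
\end{ntt}

All these data are defined over an \'etale $\Z_p[x,y]$-algebra $S^0$ of which $S$ is a localisation. For almost all $\nu$, the map $\varphi$ gives $\varphi_\nu:S^0/(p-h)\to\OO_{L_\nu}$, which is $\OO_K$-linear and sends $x_0$ to a uniformiser. The conditions on $P_i$ in Proposition \ref{prop:normal} then hold for $P_{i,\nu}$.

\begin{cns}\label{cns:wedge}
Fix such a $\nu$, and set $L=L_\nu$ and $W=W(k_L)$. Map $W[[u]]$ onto $\OO_L$ by $u\mapsto\varphi_\nu(x_0)$. For $j\ge1$, lift $\varphi_\nu(x_j)$ to $u^{n_j}w_j(u)$, with $w_j$ a unit. For almost all $\nu$ we have $n_j>2$. Lift $\varphi_\nu(y_i)$ to $q_i(u)$.

Let $s\in\sigma W[[\sigma]]$ be non-zero modulo $p$, and set $\varpi=u-s$. Let $t_j,t_i'$ be polynomials with coefficients in $\sigma W[[\sigma]]$. The associated \emph{wedge} is the homomorphism $S^0\to W[[u,\sigma]]$ given by
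\[
x_0\mapsto u,\quad x_1\mapsto u^{n_1-2}\varpi^2(w_1+t_1)(\varpi),\quad x_j\mapsto u^{n_j}(w_j+t_j)(\varpi)\ \ (j\ge2),\quad y_i\mapsto(q_i+t_i')(\varpi),
\]
and equal to $\varphi_\nu$ modulo the maximal ideal. It exists and is unique because $S^0$ is \'etale. The ring $A=W[[u,\sigma]]/(p-h)$ is a regular $\OO_K$-algebra with parameters $u,\sigma$, and $A/\sigma=\OO_L$. In $A$ we have
\begin{equation}\label{eq:break}
(p)=\big(u^{e(L)-2l}\,\varpi^{2l}\big).
\end{equation}
Substituting for $\sigma$ an element of $\sigma W[[\sigma]]$ which is non-zero modulo $p$ gives another wedge. We call it a \emph{reparametrisation}.
\end{cns}

\subsection{Residues}
In this subsection $p=2$. Modulo $2$, a wedge pulls each form $\omega$ back to a form in $u$, with $\sigma$ treated as a constant. We denote by $\mathrm{res}(\omega)\in k_L((\sigma))$ its residue at $u=s$.

\begin{lem}\label{lem:residue}
For almost all $\nu$, there is a wedge such that $\mathrm{res}(\omega)\in\wp(k_L((\sigma)))$ for all the curves of type (III).
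\end{lem}
\begin{proof}
It is enough to find a wedge for which every $\F_2$-linear combination of the residues defines a split or a ramified Artin--Schreier extension. Indeed, the compositum of these extensions is then totally ramified. So it is of the form $k_L((\sigma'))$, and we reparametrise.

\emph{A formula independent of $\nu$.} Shrinking $S^0$, we may suppose that $B_0=S^0/(2,x_0,\dots,x_d)$ is a domain. It is \'etale over $\F_2[y]$, and the $x$-adic completion of $S^0/2$ is $B_0[[x]]$. Each $\omega$ is a sum of terms $f\,x^m\,d\log x_j$ and $f\,x^m\,dy_i$, with $f\in B_0$ and all exponents $m_j\ge-M$, for a fixed $M$.

We take $t_j,t_i'$ of degree at most $2M$. For now, we treat their coefficients $t$ and the element $s$ as indeterminates. Write
\[
(w_j+t_j)(\varpi)=W_j\Big(1+\sum_{\iota\ge1}\gamma_{j\iota}\varpi^\iota\Big),\qquad (q_i+t_i')(\varpi)=y_i+\sum_{\iota\ge1}y_{i\iota}\varpi^\iota.
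\]
Let $B$ be the polynomial ring over $B_0$ in symbols $\gamma_{j\iota},y_{i\iota}$ with $\iota\le2M$. These formulas define a map $B[W_j^{\pm1}]\to k_L[[t]]$, which is the completion at a $k_L$-point. Hence it is injective, and sends non-squares to non-squares.

Set $n_1'=n_1-2$, $n_j'=n_j$ for $j\ge2$, and $Z_j=s^{n_j'}W_j$. Since $d\log\varpi^2=0$, a term of $\omega$ has no residue at $\varpi=0$ unless $m_1<0$. In that case its residue is $s^{m_0}Z_1^{m_1}\cdots Z_d^{m_d}$ times a polynomial in $s^{-1}$ over $B$, of degree at most $2M$. This polynomial involves the $n_j$ only through their parities and through powers of $1+\varpi/s$ modulo $\varpi^{2M}$. So it only depends on their classes modulo a fixed power of $2$, which are the same for almost all $\nu$. Thus $\mathrm{res}(\omega)$ is the value of a series
\[
\Phi_\omega\in B[[s,Z_1,\dots,Z_d]][1/sZ_1\cdots Z_d],
\]
which is independent of $\nu$, and in which $Z_1$ only has negative exponents.

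\emph{Removing squares.} The coordinates form a $2$-basis of $B$. So the subring of squares of $B$ has an additive complement $B'$. Call a series \emph{reduced} if the coefficient of $s^iZ^m$ lies in $B'$ whenever $i$ and all the $m_j$ are even. Replacing the square terms of $\Phi_\omega$ with their square roots does not change it modulo $\wp$, and halves the exponent of $Z_1$ in these terms. After finitely many steps, $\Phi_\omega$ is reduced. Sums of reduced series are reduced.

Let $\Phi$ be one of the finitely many $\F_2$-linear combinations of the $\Phi_\omega$. Its value is a series $\sum_b\Phi_b(t)s^b$, to which $s^iZ^m$ contributes in degree $b=i+\sum m_jn_j'$. As $\nu$ varies, this degree defines an element of $\Gamma$. It is non-zero, because $m_1\ne0$ and $1,v(x_1),\dots,v(x_d)$ are independent.

Suppose that all the terms of $\Phi$ have positive degree in $\Gamma$. By Dickson's lemma, they are multiples of finitely many of them. So for almost all $\nu$ they all have positive degree, and the value of $\Phi$ lies in $\wp(k_L((\sigma)))$ for any choice of $s$ and $t$.

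Otherwise, some term has negative degree for almost all $\nu$. Distinct terms of the same degree carry distinct monomials $W^m$, so they do not cancel. Hence the least $b$ with $\Phi_b\ne0$ is negative. If $b$ is even, $\Phi_b$ is not a square, because $\Phi$ is reduced.

\emph{Choosing $t$ and $s$.} Fix $\nu$. For each $\Phi$ of the second kind, we want $\sigma^b\Phi_b(t)$ not to be a square in $k_L((\sigma))$. This means that
\[
b\,\Phi_b(t)+\sigma\sum_\kappa\frac{\partial\Phi_b}{\partial t_\kappa}(t)\,\frac{dt_\kappa}{d\sigma}\ne0.
\]
As a series in independent variables $t_\kappa$ and $dt_\kappa/d\sigma$, the left-hand side is non-zero. Substituting $t_\kappa=\sigma^2f_\kappa^2+\sigma^3g_\kappa^2$ and $dt_\kappa/d\sigma=\sigma^2g_\kappa^2$, we get a non-zero restricted power series in the $f_\kappa,g_\kappa$. So we can choose $f_\kappa,g_\kappa\in k_L[[\sigma]]$ which work for all $\Phi$ at once.

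Finally, take $s=\sigma^q$ with $q$ odd and large. The value $\varrho$ of $\Phi$ has order at least $qb$, and it has a non-zero term of odd exponent $qb+O(1)$. This exponent is negative and smaller than $\ord(\varrho)/2$. No element of $\wp(k_L((\sigma)))+k_L[[\sigma]]$ has such a term. Hence $\varrho$ defines a ramified extension. Any lifts of $s$ and $t$ to $\sigma W[[\sigma]]$ give the wedge.
\end{proof}

\subsection{Lifting the points}
\begin{prop}\label{prop:lift}
For almost all $\nu$, there is a wedge such that each $P_{i,\nu}$ lifts to $E_i(A[1/p])$.
\end{prop}
\begin{proof}
For type (I), the point lifts along any wedge, by smoothness. The same holds for type (II), since $F(\mu\sX,\mu\sY)/\mu^2=0$ is smooth at the origin. So we suppose that $p=2$, we take the wedge of Lemma \ref{lem:residue}, and we consider a curve of type (III). We allow reparametrisations $\sigma\mapsto\sigma^{2^i}$, which do not affect the curves already treated.

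Set $\mathfrak B=\bigcup_ik_L[[\sigma^{1/2^i}]]$ and $\mathfrak A=\bigcup_ik_L[[u,\sigma^{1/2^i}]]$. We call an element \emph{small} if it vanishes at $\sigma=0$. We view the elements of Notation \ref{ntt:form} in $\mathfrak A$. Since $c$ vanishes in $\OO_L$, it becomes small after we subtract a multiple of $h$. This does not change the polar part of $\omega$. We claim that
\begin{equation}\label{eq:conic}
\sY^2+a\sX^2+\theta(\alpha\sX+\beta\sY)=c
\end{equation}
has a small solution in $\mathfrak A$.

Since $(a)=(u)$, every element of $\mathfrak A$ is uniquely of the form $\sY^2+a\sX^2$. The Cartier operator is given by $C((\sY^2+a\sX^2)\,da)=\sX\,da$. For a small $f\in\mathfrak A$, define $\sX,\sY$ by $c+\theta f=\sY^2+a\sX^2$. They are small, and
\[
gc+\vartheta f=(\alpha\sY+a\beta\sX)^2+a(\alpha\sX+\beta\sY)^2.
\]
So $f=\alpha\sX+\beta\sY$, and \eqref{eq:conic} holds, as soon as $\zeta=f\,da/\vartheta$ satisfies
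\begin{equation}\label{eq:cartier}
\zeta-C\zeta=C\omega.
\end{equation}

We first solve \eqref{eq:cartier} in $\mathfrak M=\vartheta^{-1}\mathfrak A\,du/\mathfrak A\,du$. This is a finite free $\mathfrak B$-module, stable under $C$. Over $\Frac\mathfrak B$, it has a basis of forms $du/u^i$ and $du/\varpi^i$. The operator $C$ fixes those with $i=1$, and is nilpotent on the span of the others. Hence there is a solution over $\Frac\mathfrak B$ if the residues of $\omega$ at $u=0$ and $u=s$ lie in the image of $\wp$. The second one does, by Lemma \ref{lem:residue}. Their sum is a small element of $\mathfrak B$, so the first one does too.

The solution lies in $\mathfrak M$, because $\|\zeta\|\le\max(1,\|\zeta\|^{1/2})$ for the norm defined by this lattice. Its value at $\sigma=0$ is fixed by $C$, so it is $0$ or $du/u$. Subtracting $du/u$ if needed, we get a small solution. Lift it to a small $\zeta_0\in\vartheta^{-1}\mathfrak A\,du$. The error $\zeta_0-C\zeta_0-C\omega$ is of the form $f_1\,du/u$, with $f_1\in u\mathfrak A$ small. Then $\zeta_0+\sum_{i\ge1}f_1^{2^i}\,du/u$ is a small solution of \eqref{eq:cartier}. This proves the claim.

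We reparametrise so that the solution lies in $k_L[[u,\sigma]]$, and lift it to $\sX_1,\sY_1\in\sigma A$. Recall that $2\in(\theta^3)$. By \eqref{eq:G}, we have $G(\sX_1,\sY_1)\in\theta^3A\cap\sigma A=\sigma\theta^3A$, and the two partial derivatives of $G$ at this point generate $\theta A$. By Hensel's lemma, $G(\sX_1+\theta\sX,\sY_1+\theta\sY)/\theta^2$ has a zero in $(\sigma A)^2$. This is a lift of $P_{i,\nu}$.
\end{proof}

\begin{thm}\label{thm:finite}
Let $X=E_1\times\dots\times E_r\times X_0$, where the $E_i$ are elliptic curves and $X_0$ has a smooth projective model over $\OO_K$. Then $\CH_0(X)/n$ is finite for all $n\ge1$.
\end{thm}
\begin{proof}
Suppose not. By Theorem \ref{thm:bounded}, we have $M_e(X)\ne M_{e-1}(X)$ for infinitely many $e$. So there are points $z_\nu\in X(L_\nu)$ with $e(L_\nu)\to\infty$ and $[z_\nu]\notin M_{e(L_\nu)-1}(X)$. This remains true if we replace $L_\nu$ with an unramified extension of degree prime to $n$. Hence we may suppose that $|k_{L_\nu}|\to\infty$.

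By Proposition \ref{prop:lift}, for some $\nu$ there is a wedge such that the components of $z_\nu$ in the $E_i$ lift to $A[1/p]$. The component in $X_0$ lifts by smoothness. Both exponents in \eqref{eq:break} are positive and smaller than $e(L_\nu)$. The ideal $(u,\varpi)$ is $\m_A$-primary, because $s\ne0$ in $A/u=k_L[[\sigma]]$. Proposition \ref{prop:local} gives $[z_\nu]\in M_{e(L_\nu)-1}(X)$, a contradiction.
\end{proof}

\subsection{The main result}
Let $X=E_1\times\dots\times E_r$. By \cite[Corollary 2.4.1]{RS}, $T(X)$ is a direct summand of $\CH_0(X)$, and it is the direct sum of the Somekawa groups $K(K;E_{i_1},\dots,E_{i_m})$ with $i_1<\dots<i_m$ and $m\ge2$. It is generated by norms, from finite extensions of $K$, of external products of zero-cycles in which at least two factors have degree zero.

\begin{lem}\label{lem:rank}
For every prime $\ell$, we have $\Hom(T(X),\Z_\ell)=0$.
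\end{lem}
\begin{proof}
In view of these generators, and since $K$ is arbitrary, it is enough to prove the following. For any homomorphism $\chi:\CH_0(E_1\times E_2)\to\Z_\ell$, the biadditive map
\[
\beta(P,Q)=\chi\big(((P)-(0))\times((Q)-(0))\big)
\]
is zero on $E_1(K)\times E_2(K)$. The $K$-points of an abelian variety have a subgroup of finite index isomorphic to a power of $\Z_p$. This settles the case $\ell\ne p$. For $\ell=p$, it shows that homomorphisms to $\Z_p$ are $\Q_p$-linear functions of the logarithm. Hence $\beta(P,Q)=\sum b_{\sigma\tau}\,\sigma(\log P)\,\tau(\log Q)$, where $\sigma,\tau$ run over the $\Q_p$-embeddings of $K$ in $\overline K$.

Let $Z\subset E_1\times E_2$ be a smooth ample curve through the origin. The invariant forms restrict to independent forms $\omega_1,\omega_2$ on $Z$, which we complete to a basis $(\omega_i)$ of the regular forms. Let $l_i(t)=\int_0^t\omega_i$, where $t$ is a local parameter at the origin. For $(P,Q)\in Z(K)$, the cycle defining $\beta(P,Q)$ is a sum of cycles of degree zero on $Z$, $E_1\times0$ and $0\times E_2$. Thus, for small $t\in K$,
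\[
\sum_{\sigma,\tau} b_{\sigma\tau}\,\sigma(l_1(t))\,\tau(l_2(t))=\sum_{\sigma,i} c_{\sigma i}\,\sigma(l_i(t)),
\]
for some constants $c_{\sigma i}$. The $\sigma(t)$ are linear coordinates on $K\otimes_{\Q_p}\overline K$. So this is an identity of power series in independent variables $t_\sigma$.

For $\sigma\ne\tau$, differentiating in $t_\sigma$ and $t_\tau$ gives $b_{\sigma\tau}\,\sigma\omega_1\otimes\tau\omega_2+b_{\tau\sigma}\,\sigma\omega_2\otimes\tau\omega_1=0$. Hence $b_{\sigma\tau}=0$. Suppose that $b_{\sigma\sigma}\ne0$, and extend scalars along $\sigma$. Then $l_1l_2$ is a linear combination of the $l_i$. Differentiating, we see that $l_1+fl_2$ is a rational function, where $f=\omega_1/\omega_2$ is not constant. Differentiating again, we see that $l_2$ is a rational function. This is absurd, because $\omega_2$ is not exact.
\end{proof}

\begin{thm}\label{thm:main}
Let $p$ be any prime, and let $E_1,\dots,E_r$ be any elliptic curves over a finite extension of $\Q_p$. Then $T(E_1\times\dots\times E_r)$ is the direct sum of a finite group and a divisible group.
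\end{thm}
\begin{proof}
The group $T=T(X)$ is a direct summand of $\CH_0(X)$ and of $A_0(X)$. By Theorem \ref{thm:finite}, $T/\ell$ is finite for every prime $\ell$. So the $\ell$-adic completion of $T$ is a finitely generated $\Z_\ell$-module, which is finite by Lemma \ref{lem:rank}. By Theorem \ref{thm:SS}, it is zero for all but finitely many $\ell$. Hence there is $m\ge1$ such that $mT$ is divisible. A divisible subgroup is a direct summand, and $T/m$ is finite.
\end{proof}

\begin{cor}
For $r\ge2$, the Somekawa group $K(K;E_1,\dots,E_r)$ is the direct sum of a finite group and a divisible group.
\end{cor}
\begin{proof}
It is a direct summand of $T(X)$.
\end{proof}

\begin{ex}
Let $E$ be the curve $y^2=x^3-x$ over $\Q_2$. It has potentially supersingular reduction and conductor $2^5$, so it is wildly ramified. Theorem \ref{thm:main} applies to any product of twists of $E$, over any finite extension of $\Q_2$.
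\end{ex}

\end{document}
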